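\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathcal T}}
\def\D{{\mathcal D}}
\def\E{{\bar E}}
\def\eps{\varepsilon}
\def\ff{{\mathbf f}}

\begin{document}
\title[Peakon resolution for the Camassa-Holm equation]{Peakon resolution in the energy space, with application to a Liouville property and to asymptotic stability for the Camassa-Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite energy weak solution of the Camassa-Holm equation whose local energy balance holds up to a finite measure decomposes in $H^1(\R)$, as $t\to+\infty$, into a finite or infinite train of peakons and antipeakons. This applies to conservative and dissipative solutions, with no assumption of sign, decay, regularity or smallness. We deduce a Liouville property that only requires localization in $L^\infty$ along one sequence of times. We also deduce that peakons and arbitrary trains of peakons and antipeakons are asymptotically stable for the conservative flow in the whole energy space, with an optimal smallness condition for the peakon.
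\end{abstract}
\maketitle

\section{Introduction}
The Camassa-Holm equation (C-H),
\begin{equation}
u_t-u_{txx}=-3uu_x+2u_xu_{xx}+uu_{xxx},\qquad (t,x)\in\R^2,
\end{equation}
was introduced in \cite{CH} as an integrable model for shallow water waves. For functions in $H^1(\R)$ it is understood in the form
\begin{equation}\label{CH}
u_t+uu_x+P_x=0,\qquad P=(1-\partial_x^2)^{-1}(u^2+u_x^2/2).
\end{equation}
Smooth solutions conserve the energy $E(u)=\int_\R u^2+u_x^2$, through the local law
\begin{equation}\label{loclaw}
\partial_t(u^2+u_x^2)+\partial_x(uu_x^2+2uP)=0 .
\end{equation}
They may break in finite time if the momentum density $y=u-u_{xx}$ changes sign. The solitary waves of \eqref{CH} are the peakons ($c>0$) and antipeakons ($c<0$)
$$
\varphi_c(x-ct),\qquad \varphi_c=c\varphi,\quad \varphi(x)=e^{-|x|},\quad E(\varphi_c)=2c^2 .
$$

The orbital stability of peakons is due to Constantin and Strauss \cite{CS}. It was extended to ordered trains in \cite{EM} and past wave breaking in \cite{GLW}. Molinet \cite{Mo1} proved their asymptotic stability, following the approach of Martel and Merle \cite{MM}, in the class $Y_+$ of functions whose momentum density is a non negative finite measure. His main theorem is a Liouville property: a solution in $Y_+$ whose energy and momentum remain localized, for all $t\in\R$, around a point moving with speed bounded below by a positive constant is a peakon. It yields convergence to a peakon in $H^1(x>\theta t)$ when $\|u_0-\varphi_c\|_{H^1}\le\eta_0(\theta/c)^8$. In \cite{Mo2} he allowed finite measures $y$ whose negative part lies to the left of the positive part, a configuration which excludes collisions.

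For large data, McKean \cite{McK} conjectured that solutions split into a train of peakons. This was known for multipeakons \cite{BSS}, and Eckhardt and Teschl \cite{ET1,ET2} proved it by inverse spectral methods for solutions whose momentum density is a finite signed measure at all times. Their asymptotics are uniform in sectors that contain finitely many peakons, and they include explicit phase shifts. Eckhardt \cite{Eck} built the inverse spectral transform of the conservative flow for data with an exponentially weighted energy, and pointed out that the same asymptotics can be obtained there; see also \cite{EK2}. These results use solutions of the spectral problem with prescribed exponential behavior at infinity, which are not available for general data in $H^1(\R)$.

In this paper we prove the decomposition into peakons in the energy norm and on the whole energy space. We work with the following solutions.

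\begin{definition}\label{defsol}
Let $I=\R$ or $I=\R_+=[0,+\infty[$. A \emph{weak solution} on $I$ is a function $u\in L^\infty(I;H^1)\cap C(I;L^2)$ that satisfies \eqref{CH} in the sense of distributions. Its \emph{energy defect} is the distribution
$$
D=-\partial_t(u^2+u_x^2)-\partial_x(uu_x^2+2uP)
$$
on the interior of $I\times\R$. We call $u$ \emph{admissible} if $D$ is a finite signed measure, and \emph{conservative} if $D=0$.
\end{definition}

If $u$ satisfies the local energy inequality $D\ge0$, then it is admissible, since testing with cut-off functions bounds the mass of $D$ by $\sup E(u)$. This is the case of the vanishing viscosity, dissipative and $\alpha$-dissipative solutions of \cite{XZ,BC2,GHR}. For any $u_0\in H^1(\R)$ there is a conservative solution on $\R$ with $u(0)=u_0$ and $E(u(t))=E(u_0)$ for almost every $t$ (\cite{BC1,HR1}; see \cite{BCZ} for uniqueness). We call it the conservative solution emanating from $u_0$. The solutions in $Y_+$ of \cite{CM,Mo1} are conservative.

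For $v\in H^1(\R)$, consider the numbers $c\neq0$ such that
$$
-f''+\tfrac14f=\tfrac1{2c}(v-v'')f
$$
has a non trivial solution in $H^1(\R)$. We list the positive ones as $c_1(v)>c_2(v)>\dots$ and the negative ones as $c_{-1}(v)<c_{-2}(v)<\dots$, and we complete each list with zeros if it is finite. We will see that $2\sum_jc_j(v)^2=E(v)$.

\begin{theorem}[Peakon resolution]\label{resolution}
Let $u$ be an admissible solution on $\R_+$. There exist a possibly empty set $J\subset\Z\setminus\{0\}$, a square summable family $(c_j^*)_{j\in J}$ of non zero real numbers and smooth functions $(x_j)_{j\in J}$ such that, as $t\to+\infty$,
\begin{equation}\label{res1}
\dot x_j(t)\to c_j^*,\qquad |x_i(t)-x_j(t)|\to\infty\ \ (i\ne j),\qquad u(t,\cdot+x_j(t))\rightharpoonup\varphi_{c_j^*}\ \text{ in }H^1(\R),
\end{equation}
and, for every finite set $J'\subset J$,
\begin{equation}\label{res2}
\lim_{t\to+\infty}\Bigl\|u(t)-\sum_{j\in J'}\varphi_{c_j^*}(\cdot-x_j(t))\Bigr\|_{H^1(\R)}^2=2\sum_{j\in J\setminus J'}(c_j^*)^2 .
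\end{equation}
If $u$ is the conservative solution emanating from $u_0\in H^1(\R)$, then $J=\{j: c_j(u_0)\neq0\}$, the speeds $c_j^*=c_j(u_0)$ are pairwise distinct, and
\begin{equation}\label{res3}
x_j(t)=c_j^*t+o(\sqrt t).
\end{equation}
\end{theorem}

\begin{remark}
There is no radiation: by \eqref{res2}, the left-hand norm tends to $0$ if $J'$ is replaced by finite sets $J'(t)$ that increase slowly enough to $J$. The symmetry $u(t,x)\mapsto u(-t,-x)$ gives the same result as $t\to-\infty$, with the same speeds in the conservative case. Weak solutions whose defect is not a finite measure are not considered here.
\end{remark}

\begin{remark}
The exponent $1/2$ in \eqref{res3} cannot be lowered, even if $y\ge0$ (Proposition \ref{sharp}). In particular the phase shifts of \cite{ET1,ET2} do not exist for general data in $H^1(\R)$.
\end{remark}

The first consequence is a Liouville property that contains Theorem 1.1 of \cite{Mo1}.

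\begin{theorem}\label{liouville}
Let $u$ be a weak solution on $\R$ with $D\ge0$. Assume that there are sequences $t_n\to-\infty$ and $(x_n)\subset\R$ such that
\begin{equation}\label{loc}
\lim_{R\to\infty}\ \limsup_{n\to\infty}\ \sup_{|x|\ge R}|u(t_n,x_n+x)|=0 .
\end{equation}
Then there exist $c,x_0\in\R$ such that $u(t)=\varphi_c(\cdot-x_0-ct)$ for all $t\in\R$. If $u$ is conservative, the same holds when $t_n\to+\infty$.
\end{theorem}

\begin{remark}
A symmetric peakon-antipeakon pair, continued by $0$ after the collision, shows that $t_n\to+\infty$ is not enough when $D\geq 0$. Its image under $(t,x)\mapsto(-t,-x)$ shows that the sign condition on $D$ is needed.
\end{remark}

The second consequence is asymptotic stability in the energy space.

\begin{theorem}\label{asympstab}
Let $0<\theta<c$ and let $u$ be the conservative solution emanating from $u_0\in H^1(\R)$, with
\begin{equation}\label{small}
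\delta:=\|u_0-\varphi_c\|_{H^1}<\sqrt2\,\theta .
\end{equation}
There exist $c^*>0$ with $|c^*-c|\le\delta/\sqrt2$ and a smooth function $x(\cdot)$ with $\dot x(t)\to c^*$ such that $u(t,\cdot+x(t))\rightharpoonup\varphi_{c^*}$ in $H^1(\R)$ as $t\to+\infty$, and
$$
\lim_{t\to+\infty}\|u(t)-\varphi_{c^*}(\cdot-x(t))\|_{H^1(|x|>\theta t)}=0,\qquad
\lim_{t\to+\infty}\|u(t)-\varphi_{c^*}(\cdot-x(t))\|_{H^1(\R)}\le\delta .
$$
For no value of $\theta$ can the constant $\sqrt2$ in \eqref{small} be increased.
\end{theorem}

Theorem \ref{trains} extends this result to trains with arbitrary signs, order and spacing. Remark \ref{dissip} shows that it fails for the dissipative flow.

The proofs use the Lax pair but no inverse spectral theory. The quadratic spectral problem, its first order form and the trace formula are taken from the work of Eckhardt and Kostenko \cite{EK1} and Eckhardt \cite{Eck}; we prove the properties we need for all finite energy data. The passage to asymptotic objects and the weight in Lemma \ref{speed} come from \cite{MM,Mo1}, and Lemma \ref{reg} is a commutator estimate in the spirit of \cite{DL}. The two main steps are the following. The variation in time of the spectrum is controlled by the energy defect. For a conservative solution, an eigenfunction with eigenvalue $c$ is located near $x=ct$, as one sees by following its tails at distance of order $t$. Distinct eigenvalues therefore separate, and an asymptotic object with a single eigenvalue is a peakon.

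Section \ref{s2} collects the properties of admissible solutions. Section \ref{s3} treats the spectral problem at a fixed time, and Section \ref{s4} its evolution. Theorems \ref{resolution} and \ref{liouville} are proved in Section \ref{s5}, and the stability results in Section \ref{s6}. The appendix contains the commutator estimate and the optimality of the exponent in \eqref{res3}.

\section{Admissible solutions and asymptotic objects}\label{s2}
Since energy may concentrate, we keep track of an energy measure. Let $\D$ be the set of pairs $(u,\mu)$, where $u\in H^1(\R)$ and $\mu$ is a finite measure, such that
$$
\nu:=\mu-(u^2+u_x^2)\,dx\ge0 .
$$
For such a pair we set
$$
w=\mu-u^2dx=u_x^2\,dx+\nu,\qquad P=(1-\partial_x^2)^{-1}(u^2+w/2)=\tfrac14e^{-|\cdot|}*(u^2+\mu).
$$
Throughout, $\E>0$ is an upper bound for $\mu(\R)$. We have
\begin{equation}\label{P}
\|P\|_{L^1}+\|P\|_{L^\infty}\le2\E,\qquad |P_x|\le P,\qquad u(x)^2+\mu([x-1,x+1])\le CP(x).
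\end{equation}
We write $(u_n,\mu_n)\rightharpoonup(u,\mu)$ if $\mu_n(\R)\le\E$, $u_n\rightharpoonup u$ in $H^1$ and $\mu_n\to\mu$ against $C_0(\R)$. The set $\D$ is closed under this convergence.

\begin{definition}
An \emph{admissible pair} on $I$ is a map $t\mapsto(u(t),\mu(t))\in\D$, with $\mu(t)(\R)\le\E$ and $u\in C(I;L^2)$, such that $u_t+uu_x+P_x=0$ and such that, for some finite signed measure $D$,
\begin{equation}\label{bal}
\int\chi\,d\mu(t)-\int\chi\,d\mu(s)=\int_s^t\!\!\int u\chi'\,(dw+2P\,dx)\,d\tau-\iint_{]s,t]\times\R}\chi\,dD
\end{equation}
for all $s<t$ in $I$ and $\chi\in C_c^\infty(\R)$. It is \emph{conservative} if $D=0$.
\end{definition}

By dominated convergence, \eqref{bal} extends to $\chi$ bounded with bounded continuous derivative. Hence $\mu$ is right continuous for the tight topology, and continuous if $D=0$.

An admissible solution $u$ defines an admissible pair with $\nu(t)=0$ for almost every $t$. Indeed, $t\mapsto\int(u^2+u_x^2)\chi$ agrees almost everywhere with a function of locally bounded variation. We let $\mu(t)$ be the essential right limit of the energy density, and $\nu(t)\ge0$ by weak lower semicontinuity. For the conservative solution emanating from $u_0$ we have $\mu(t)(\R)=E(u_0)$ for all $t$, so that $\nu(0)=0$.

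For an admissible pair, $u_t$ is bounded in $L^2$. By interpolation,
\begin{equation}\label{holder}
\|u(t)-u(s)\|_{L^2}\le C|t-s|,\qquad \|u(t)-u(s)\|_{L^\infty}\le C|t-s|^{1/2}.
\end{equation}
Subtracting $(u^2)_t=-2u(uu_x+P_x)$ from \eqref{bal} gives
\begin{equation}\label{eqw}
w_t+(uw)_x=2(u^2-P)u_x-D .
\end{equation}

\begin{lemma}\label{speed}
Let $(u,\mu)$ be an admissible pair on $\R_+$ and $v_0=5\sqrt\E$. Then
$$
\lim_{R\to\infty}\ \sup_{t\ge0}\Bigl(\int_{|x|\ge R+v_0t}P(t,x)\,dx+\sup_{|x|\ge R+v_0t}P(t,x)\Bigr)=0 .
$$
\end{lemma}
\begin{proof}
Let $\Psi(x)=\frac2\pi\arctan(e^{x/6})$. Since $|\Psi''|\le\Psi'/6$, we have $e^{-|\cdot|}*\Psi'\le\frac{12}5\Psi'$. Thus $\int P\Psi'\le2\int\Psi'd\mu$, and the flux in \eqref{bal} with $\chi=\Psi$ is at most $v_0\int\Psi'd\mu$ in modulus. The same holds for translates of $\Psi$, whence
$$
\int\Psi(x-R-v_0t)\,d\mu(t)\le\int\Psi(x-R)\,d\mu(0)+\iint\Psi(x-R)\,d|D| .
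$$
The right-hand side tends to $0$ as $R\to\infty$. Arguing in the same way on the left, we get $\sup_t\mu(t)(\{|x|\ge R+v_0t\})\to0$. The lemma follows since $P\le\frac12e^{-|\cdot|}*\mu$.
\end{proof}

\begin{lemma}\label{compact}
Let $(u,\mu)$ be an admissible pair on $\R_+$, $t_n\to+\infty$ and $(x_n)\subset\R$. There is a conservative pair $(\tilde u,\tilde\mu)$ on $\R$ such that, along a subsequence,
$$
(u,\mu)(t_n+s,x_n+\cdot)\rightharpoonup(\tilde u,\tilde\mu)(s)\qquad\text{for all }s\in\R,
$$
and $u(t_n+\cdot,x_n+\cdot)\to\tilde u$ locally uniformly on $\R^2$.
\end{lemma}
We call $(\tilde u,\tilde\mu)$ an \emph{asymptotic object} along $(t_n,x_n)$.
\begin{proof}
We have $|D|([t_n-S,+\infty[\times\R)\to0$ for each $S$. By \eqref{bal}, the functions $s\mapsto\int\chi(\cdot-x_n)\,d\mu(t_n+s)$ are therefore uniformly Lipschitz up to a locally uniformly vanishing error. Together with \eqref{holder}, Ascoli's theorem and a diagonal extraction give the convergences. The translates of $P$ converge pointwise and boundedly, because $e^{-|\cdot|}\in C_0(\R)$. So we can pass to the limit in $u_t+(u^2/2+P)_x=0$, in \eqref{bal} and in \eqref{holder}.
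\end{proof}

\section{The spectral problem in the energy space}\label{s3}
Let $H$ be $H^1(\R)$ with the scalar product $\langle f,h\rangle=\int f'h'+\frac14fh$ and the norm $\|\cdot\|$. The usual scalar product of $H^1(\R)$ is denoted by $(\cdot,\cdot)_{H^1}$. The function $k_x=e^{-|\cdot-x|/2}$ satisfies $\langle f,k_x\rangle=f(x)$ and $\|k_x\|=1$, so that $\|f\|_{L^\infty}\le\|f\|$. To $(u,\mu)\in\D$ we associate bounded self-adjoint operators $A$ and $B\ge0$ on $H$, and $\T$ on $H\times H$, by
$$
\langle Af,h\rangle=(u,fh)_{H^1},\qquad\langle B^2f,h\rangle=\int fh\,d\nu,\qquad \T=\frac12\begin{pmatrix}A&B\\B&0\end{pmatrix}.
$$
By an \emph{eigenvalue} of $(u,\mu)$ we mean a non zero eigenvalue $c$ of $\T$, and we always write $z=1/(2c)$. The eigenvectors are the vectors $(f,zBf)$, $f\ne0$, with $f=zAf+z^2B^2f$, that is
\begin{equation}\label{spec}
-f''+\tfrac14f=z(u-u'')f+z^2\nu f .
\end{equation}
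We call $f$ an \emph{eigenfunction}. It is \emph{normalized} if $\|f\|^2+z^2\int f^2d\nu=1$.

With $g=f'-zu'f$ and $\psi=(f,g)$, equation \eqref{spec} is equivalent to
\begin{equation}\label{sys}
\psi'=U\psi,\qquad U=\begin{pmatrix}zu'&1\\ \frac14-zu-z^2w&-zu'\end{pmatrix}.
\end{equation}
Here $f\in H^1_{loc}$, and $g\in BV_{loc}$ is taken left continuous. The measure $w$ only multiplies the continuous function $f$. The Cauchy problem for \eqref{sys} is uniquely solvable, and the Wronskian $\psi_1\wedge\psi_2=\det(\psi_1,\psi_2)$ of two solutions is constant (see \cite[Appendix A]{Eck}). Note that $U$ is affine in $(u,w)$.

If $f_1,f_2$ are eigenfunctions for the same eigenvalue, their Wronskian $f_1f_2'-f_1'f_2$ is integrable, hence zero. So \emph{eigenvalues are simple}. By the next lemma $\T$ is compact. We label its eigenvalues $c_j$, $j\in\Z\setminus\{0\}$, as in the introduction. By the min-max principle each $c_j$ depends continuously on $\T$ in operator norm. We denote by $f_j$ a normalized eigenfunction if $c_j\ne0$, and set $f_j=0$ otherwise.

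\begin{lemma}\label{static}
Let $(u,\mu)\in\D$.
\begin{enumerate}
\item[(i)] The Hilbert-Schmidt norm of $A$ is $\sqrt2\|u\|_{H^1}$, and $2\sum_jc_j^2=\mu(\R)$.
\item[(ii)] $\sum_jf_j(x)^2\le1$ and $\sum_jc_j^2f_j(x)^2\le CP(x)$ for all $x$.
\item[(iii)] If $\ff=(f,h)$ is a unit vector, then $|\langle\T\ff,\ff\rangle|\le\sqrt\E\,\|f\|_{L^\infty}$. In particular $\|f_j\|_{L^\infty}^2\ge c_j^2/\E$.
\item[(iv)] If $c$ is the only eigenvalue, then $\nu=0$ and, for some $x_0$, $u=\varphi_c(\cdot-x_0)$ and the eigenfunctions are the multiples of $k_{x_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For a finite sum $u=\sum p_i\varphi(\cdot-q_i)$ we have
\begin{equation}\label{Amulti}
A=2\sum p_i\,k_{q_i}\otimes k_{q_i},
\end{equation}
so that $\|A\|_{HS}^2=4\sum p_ip_le^{-|q_i-q_l|}=2\|u\|_{H^1}^2$. Such sums are dense in $H^1$, and $u\mapsto A$ is continuous in operator norm, so the identity holds for all $u$. Since $B^2=\int k_x\otimes k_x\,d\nu(x)$, we have $\|B\|_{HS}^2=\nu(\R)$. Hence $\|\T\|_{HS}^2=\mu(\R)/2$.

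(ii) The first bound is Bessel's inequality for $(k_x,0)$. The second sum equals $\frac14(\|Ak_x\|^2+\|Bk_x\|^2)$, which is at most $C\int k_x^2\,d\mu$ by the Cauchy-Schwarz inequality.

(iii) We have $\|f^2\|_{H^1}\le2\|f\|_{L^\infty}\|f\|$ and $\|Bf\|\le\nu(\R)^{1/2}\|f\|_{L^\infty}$. Thus
$$
|\langle\T\ff,\ff\rangle|=\bigl|\tfrac12(u,f^2)_{H^1}+\langle Bf,h\rangle\bigr|\le\|f\|_{L^\infty}\bigl(\|u\|_{H^1}\|f\|+\nu(\R)^{1/2}\|h\|\bigr)\le\sqrt\E\,\|f\|_{L^\infty}.
$$

(iv) Here $\T=c\,\ff\otimes\ff$ with $\ff=(f,h)$ a unit vector. The lower right block gives $h=0$, so $B=0$, $\nu=0$ and $A=2c\,f\otimes f$. If $\chi_1,\chi_2$ are test functions with disjoint supports, then $\langle A\chi_1,\chi_2\rangle=0$, so $\langle f,\chi_1\rangle\langle f,\chi_2\rangle=0$. Therefore $\frac14f-f''\in H^{-1}$ is supported at one point $x_0$, and $f=\pm k_{x_0}$. By \eqref{Amulti} and (i), $u=\varphi_c(\cdot-x_0)$.
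\end{proof}

From now on, constants may depend on $\E$ and on a compact subset of $\R\setminus\{0\}$ containing $z$. We use the coordinates
$$
a=f/2-g,\qquad b=f/2+g,\qquad f=a+b,\qquad|\psi|=|a|+|b| .
$$

\begin{lemma}\label{ode}
There exist $C,\eta>0$ such that every solution of \eqref{sys} has the following properties.
\begin{enumerate}
\item[(i)] For all $x,x'$, $|\psi(x')|\le C\exp\bigl(\frac12|x'-x|+C|\int_x^{x'}\sqrt P|\bigr)|\psi(x)|$.
\item[(ii)] If $\psi$ is bounded and $P\le\eta$ on $[X,+\infty[$, then $|b|\le|a|/2$ on this interval and
$$
|\psi(x)|\le C\exp\Bigl(-\frac{x-X}2+C\int_X^x\sqrt P\Bigr)|\psi(X)|,\qquad x\ge X .
$$
The symmetric statement holds near $-\infty$, with $a$ and $b$ exchanged.
\end{enumerate}
\end{lemma}
\begin{proof}
With $\sigma=zu+z^2w$, the system reads
$$
a'=-a/2+\alpha,\quad b'=b/2+\beta,\qquad\alpha=zu'b+\sigma f,\quad\beta=zu'a-\sigma f .
$$
We have $|\alpha|+|\beta|\le|\psi|\,m$, where $m=|zu'|+2|\sigma|$, and \eqref{P} gives $m([x,x+1])\le C\sqrt{P(x)}$. Variation of constants and Gronwall's lemma for measures give (i) for $x'\ge x$. The case $x'\le x$ follows by the reflection $x\mapsto-x$, which exchanges $a$ and $b$; note that the jumps of $\psi$ are bounded by $C|f|$.

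For (ii), let $X\le x\le x'$ and $S=\sup_{[x,\infty[}|\psi|$. Since $b$ is bounded,
$$
a(x')=e^{(x-x')/2}a(x)+\int_{[x,x'[}e^{(s-x')/2}\alpha(ds),\qquad b(x')=-\int_{[x',\infty[}e^{(x'-s)/2}\beta(ds).
$$
Both integrals are bounded by $C\sqrt\eta\,S\le S/4$ if $\eta$ is small. Thus $S\le2|a(x)|$ and $|b(x)|\le|a(x)|/2$. Then $|\psi|\le\frac32|a|$, and we apply Gronwall's lemma to $e^{x/2}|a(x)|$.
\end{proof}

By (i), any solution satisfies
\begin{equation}\label{harnack}
\sup_{[x,x+1]}|\psi|\le C\inf_{[x,x+1]}|\psi| .
\end{equation}
If $f$ is a normalized eigenfunction, then $\|\psi\|_{L^2}\le C$, and so
\begin{equation}\label{l2}
\sum_{n\in\Z}\ \sup_{[n,n+1]}|\psi|^2\le C .
\end{equation}

\begin{lemma}\label{weak}
Assume that $(u_n,\mu_n)\rightharpoonup(u,\mu)$.
\begin{enumerate}
\item[(i)] Let $z_n\to z\neq0$. Any locally bounded sequence of solutions $(f^n,g^n)$ of the systems \eqref{sys} for $(u_n,\mu_n,z_n)$ has a subsequence that converges in $L^\infty_{loc}\times L^2_{loc}$ to a solution for $(u,\mu,z)$. Every solution for $(u,\mu,z)$ is such a limit. If the $f^n$ are normalized eigenfunctions, their limit is either $0$ or an eigenfunction.
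\item[(ii)] Let $c$ be an eigenvalue of $(u,\mu)$ with normalized eigenfunction $f$, and let $0<\gamma<|c|$. If $c^n_j,f^n_j$ are the eigenvalues and normalized eigenfunctions of $(u_n,\mu_n)$, then
$$
\liminf_{n\to\infty}\sum_{|c_j^n-c|<\gamma}f_j^n(x)^2\ge f(x)^2\qquad\text{for all }x\in\R .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{sys}, $f^n$ is bounded in $H^1_{loc}$ and $g^n$ in $BV_{loc}$, which gives compactness. Each product in \eqref{sys} has a weakly convergent and a strongly convergent factor, so the limit is a solution. The solutions with data $(1,0)$ and $(0,1)$ at $0$ are locally bounded by Lemma \ref{ode}, and their limits have Wronskian $1$. Thus they span all solutions. Normalized eigenfunctions are bounded in $H$ and satisfy \eqref{l2}, whence the last claim.

(ii) It suffices to prove the bound along a subsequence of any given subsequence. Take solutions $(f^n,g^n)$ with parameter $z=1/(2c)$ that converge to $(f,g)$. Let $R>|x|$, and let $\chi$ be equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, with $C^2$ norm bounded independently of $R$. Set $h_n=\chi f^n$ and $\ff_n=(h_n,zB_nh_n)$. Testing the equation for $f^n$ against $\chi h$, we find
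$$
\langle h_n-zA_nh_n-z^2B_n^2h_n,h\rangle=\int(2\chi'h'+\chi''h)f^n,\qquad h\in H .
$$
Hence $\|(\T_n-c)\ff_n\|\le C\sup_{R\le|\xi|\le R+1}|f^n(\xi)|$. With $G_n=\chi g^n+\chi'f^n$, we also have
$$
\|\ff_n\|^2=\int\bigl(G_n^2+2zu_n'h_nG_n+\tfrac14h_n^2\bigr)dx+z^2\int h_n^2\,dw_n .
$$
This expression passes to the limit in $n$, and its limit $\|\chi f\|^2+z^2\int\chi^2f^2d\nu$ tends to $1$ as $R\to\infty$. Let $\Pi_n$ be the spectral projection of $\T_n$ on $]c-\gamma,c+\gamma[$. The sum in the statement is $\|\Pi_n(k_x,0)\|^2$, and
$$
|f^n(x)|=|\langle\ff_n,(k_x,0)\rangle|\le\|\ff_n\|\,\|\Pi_n(k_x,0)\|+\gamma^{-1}\|(\T_n-c)\ff_n\| .
$$
We let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Evolution of the spectrum and of the eigenfunctions}\label{s4}
\subsection{The Lax pair for admissible solutions}
Let $(u,\mu)$ be an admissible pair, $z\neq0$ and $c=1/(2z)$. With $r=u/2+z(P-u^2)$, we set
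$$
V_0=\begin{pmatrix}0&-c\\-c/4&0\end{pmatrix},\qquad e_{21}=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad V=V_0+r\,e_{21},\qquad W=V-uU .
$$
Since $P_{xx}=P-u^2-w/2$, we have
\begin{equation}\label{comm}
[U,V]=\begin{pmatrix}zP_{xx}&-u_x\\ u_x/4-2zu_xr&-zP_{xx}\end{pmatrix}.
\end{equation}
It follows that, in the sense of distributions,
\begin{equation}\label{zc}
U_t-W_x+[U,V]=z^2D\,e_{21}.
\end{equation}
Indeed, the diagonal entries of the left-hand side are $\pm z\partial_x(u_t+uu_x+P_x)$, the upper right entry is $u_x-u_x$, and the lower left entry is
$$
-z(u_t+uu_x+P_x)-z^2\bigl(w_t+(uw)_x-2(u^2-P)u_x\bigr),
$$
which equals $z^2D$ by \eqref{eqw}.

We regularize \eqref{zc}. Fix smooth probability densities $\rho^0$ and $\rho^1$, compactly supported in $]0,1[$ and $]-1,1[$. For a function or a measure $G$ and $0<\eps<1$, let
$$
G_\eps(t,x)=\iint\rho^0(\tau)\rho^1(\xi)\,G(t+\eps^2\tau,x+\eps\xi)\,d\tau\,d\xi .
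$$
We write $\|G\|_{ul}=\sup_x\int_x^{x+1}|G|$. The matrices $U_\eps(t)$, $W_\eps(t)$ and their $z$-derivatives are bounded in this norm, uniformly in $t$ and $\eps$. The next lemma is proved in the appendix.

\begin{lemma}\label{reg}
\begin{enumerate}
\item[(i)] The pair $(u_\eps,u_\eps^2+w_\eps)(t)$ belongs to $\D$, has mass at most $\E$, and its matrix in \eqref{sys} is $U_\eps(t)$. The map $t\mapsto(u_\eps,w_\eps)(t)\in H^1\times L^1$ is of class $C^1$. For every $t$, as $\eps\to0$, we have $u_\eps(t)\to u(t)$ in $H^1$, $w_\eps(t)\to w(t)$ tightly, and the associated operator $\T^\eps(t)$ tends to $\T(t)$ in norm.
\item[(ii)] We have
\begin{equation}\label{zce}
\partial_tU_\eps-\partial_xW_\eps+[U_\eps,W_\eps]=z^2D_\eps\,e_{21}+K^\eps ,
\end{equation}
where $K^\eps$ is a polynomial in $z$ of degree at most $3$. Each of its coefficients $\kappa^\eps$ satisfies $\int_{t_1}^{t_2}\|\kappa^\eps(t)\|_{ul}\,dt\to0$ for all $t_1<t_2$ in $I$.
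\end{enumerate}
\end{lemma}

All the matrices above are traceless. For traceless $M$ we have $M\psi_1\wedge\psi_2=-\psi_1\wedge M\psi_2$. Hence, for smooth $M$ and $U$,
\begin{equation}\label{wedge}
\psi_x=U\psi\quad\Longrightarrow\quad\partial_x(\psi\wedge M\psi)=\psi\wedge(M_x-[U,M])\psi .
\end{equation}

\subsection{Variation of the eigenvalues}
\begin{proposition}\label{drift}
The eigenvalues $c_j(t)$ of an admissible pair satisfy
$$
\sum_j|c_j(t)^2-c_j(s)^2|\le\tfrac12|D|(]s,t]\times\R),\qquad s<t .
$$
If $D\ge0$, each $|c_j(\cdot)|$ is non increasing. If $D=0$, each $c_j(\cdot)$ is constant.
\end{proposition}
\begin{proof}
We first consider the regularized pair, with continuous eigenvalues $c_j^\eps(t)$ and normalized eigenfunctions $f_j^\eps(t)$, and we omit the indices. The operators $A$ and $B^2$ are $C^1$ in $t$. When $c\ne0$, the self-adjoint Fredholm operator $1-zA-z^2B^2$ has kernel $\R f$, and $\langle(A+2zB^2)f,f\rangle=1/z\ne0$. By the implicit function theorem, $z$ and $f$ are locally $C^1$ in $t$. We differentiate $f=zAf+z^2B^2f$ and take the scalar product with $f$. Since $\nu=w-u_x^2$, this gives
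$$
\frac{\dot z}z=-\int\bigl((zu_t+z^2w_t)f^2+2zu_{xt}fg\bigr)=\int\psi\wedge U_t\psi ,
$$
where $U_t$ is computed at fixed $z$. We insert \eqref{zce}. By \eqref{wedge}, the terms containing $W_\eps$ form an exact derivative, whose integral vanishes because $W_\eps$ is bounded and $\psi\to0$ at infinity. Thus
$$
\frac d{dt}(c_j^\eps)^2=-\frac12\int(f_j^\eps)^2D_\eps\,dx-2(c_j^\eps)^2\int\psi\wedge K^\eps\psi\,dx .
$$
Fix $\gamma>0$. On the set of times where $|c_j^\eps|>\gamma$, the parameter $z$ stays in a compact subset of $\R\setminus\{0\}$. By \eqref{l2} and Lemma \ref{reg}, the last term tends to $0$ in $L^1$ on this set, locally in time. Therefore
$$
\Bigl[\max\bigl((c_j^\eps)^2,\gamma^2\bigr)\Bigr]_s^t=-\frac12\int_s^t\mathbf 1_{|c_j^\eps|>\gamma}\int(f_j^\eps)^2D_\eps\,dx\,d\tau+o(1)\qquad(\eps\to0).
$$
We sum the absolute values over finitely many $j$, using $\sum_j(f_j^\eps)^2\le1$ and $\int_s^t\!\int|D_\eps|\le|D|(]s,t+\eps^2]\times\R)$. Letting $\eps\to0$ and then $\gamma\to0$ gives the inequality. If $D\ge0$, the integral above is non negative, which gives the monotonicity.
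\end{proof}

\subsection{Localization of the eigenfunctions of a conservative solution}
In this subsection $(u,\mu)$ is a conservative pair on $\R_+$ and $c$ is one of its eigenvalues. We denote by $\psi(t)=(f(t),g(t))$ the solution of \eqref{sys} given by a normalized eigenfunction at time $t$, which is unique up to sign. We set $L=(v_0+1)T$, with $v_0$ as in Lemma \ref{speed}. Constants $C$ do not depend on $T$, $X$ or $\eps$.

\begin{lemma}\label{tails}
For $T$ large enough and all $X\ge L$,
$$
|\psi(T,\pm X)|\le C\exp\Bigl(\pm\frac{cT}2+C\int_0^T\sqrt{P(t,\pm X)}\,dt\Bigr)|\psi(0,\pm X)| .
$$
\end{lemma}
\begin{proof}
\emph{Step 1: approximate solutions of the Lax pair.} We fix $T$ and $z=1/(2c)$. By Lemma \ref{weak}, along a sequence $\eps\to0$ there are solutions $\psi^\eps(0,\cdot)$ of $\psi_x=U_\eps(0)\psi$ that converge to $\psi(0)$. Choose $x_\eps\in[0,1]$ with $\int_0^T|W_\eps(t,x_\eps)|\,dt\le CT$. We define $\psi^\eps$ on $[0,T]\times\R$ by solving first $\psi_t=W_\eps\psi$ on the line $x=x_\eps$, and then $\psi_x=U_\eps\psi$ for each $t$. This family is bounded on compact sets. By \eqref{zce}, the function $\Theta^\eps=\psi^\eps_t-W_\eps\psi^\eps$ satisfies
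$$
\Theta^\eps_x=U_\eps\Theta^\eps+K^\eps\psi^\eps,\qquad\Theta^\eps(t,x_\eps)=0 .
$$
Hence $\Theta^\eps\to0$ in $L^1(0,T;L^\infty_{loc})$.

It follows that the integrals of $\psi^\eps(t)$ over any fixed bounded interval are equicontinuous in $t$. Moreover $\psi^\eps(t)$ is bounded in $BV_{loc}$. Along a subsequence, $\psi^\eps(t)$ thus converges for every $t\in[0,T]$, in the sense of Lemma \ref{weak}, to a solution $\hat\psi(t)=(\hat f,\hat g)$ of \eqref{sys} at time $t$, with $\hat\psi(0)=\psi(0)$.

By \eqref{harnack},
$$
\frac d{dt}\int_x^{x+1}|\psi^\eps|\le C\int_x^{x+1}|\psi^\eps|+\int_x^{x+1}|\Theta^\eps| ,
$$
so that $|\hat\psi(t,x)|\le Ce^{CT}|\psi(0,x)|$. In particular $\hat\psi(t)\in L^2\cap L^\infty$, and $\hat f(t)$ belongs to $H$.

\emph{Step 2: the normalization is conserved.} We differentiate \eqref{zce} with respect to $z$ and use \eqref{wedge}, together with $2W\psi\wedge M\psi=\psi\wedge[M,W]\psi$ for traceless $M$ and $W$. Omitting $\eps$, we get
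$$
\partial_t(\psi\wedge U_z\psi)=\partial_x(\psi\wedge W_z\psi)+\psi\wedge K_z\psi+2\Theta\wedge U_z\psi ,
$$
where $\psi\wedge U_z\psi=-(uf^2+2u_xfg+2zf^2w)$. We integrate over $[0,t]\times\R$ against a cut-off function equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, and let $\eps\to0$. The last two terms disappear. By Step 1, the contribution of $W_z$ is at most $C_T\sup_{|x|\ge R}|\psi(0,x)|^2$, which tends to $0$ as $R\to\infty$. Hence
$$
\int\bigl(u\hat f^2+2u_x\hat f\hat g\bigr)dx+2z\int\hat f^2dw=\langle(A+2zB^2)\hat f,\hat f\rangle=\frac1z\Bigl(\|\hat f\|^2+z^2\int\hat f^2d\nu\Bigr)
$$
does not depend on $t$. So $\hat\psi(t)=\pm\psi(t)$, and we choose the signs so that $\hat\psi=\psi$.

\emph{Step 3: the tails.} By Lemma \ref{speed}, for $T$ large we have $P(t,x)\le\eta$ when $|x|\ge L$ and $0\le t\le T$. By Lemma \ref{ode}, $|b|\le|a|/2$ on $[X,X+1]$. There the continuous function $f=a+b$ does not vanish, and $a$ has its sign. By \eqref{harnack}, the quantity $I(t)=\int_X^{X+1}a(t,x)\,dx$ therefore satisfies
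$$
C^{-1}|\psi(t,X)|\le|I(t)|\le C|\psi(t,X)| .
$$
In the coordinates $(a,b)$, the matrix $V_0$ is $\mathrm{diag}(c/2,-c/2)$. Since $P$ is continuous, \eqref{P} gives
$$
\limsup_{\eps\to0}\int_X^{X+1}|W_\eps(t,x)-V_0|\,dx\le C\sqrt{P(t,X)} .
$$
We integrate the $a$-component of $\psi^\eps_t=W_\eps\psi^\eps+\Theta^\eps$ over $[t_1,t_2]\times[X,X+1]$ and let $\eps\to0$. This shows that $I$ is Lipschitz and that
$$
|I'(t)-\tfrac c2I(t)|\le C\sqrt{P(t,X)}\,|I(t)|\qquad\text{a.e. in }[0,T].
$$
Gronwall's lemma gives the estimate at $X$. At $-X$ we argue in the same way with $b$.
\end{proof}

\begin{proposition}\label{local}
Let $\delta>0$. As $T\to+\infty$, the points $x$ with $|f(T,x)|\ge\delta$ satisfy, uniformly,
$$
|x-cT|\le C\int_{-2L}^{2L}\sqrt{P(T,\xi)}\,d\xi+o(\sqrt T)=O(\sqrt T).
$$
\end{proposition}
\begin{proof}
By Lemma \ref{speed}, $\sup_{0\le t\le T}\int_{|\xi|\ge L}P(t,\xi)\,d\xi\to0$. Averaging over $X\in[L,2L]$ and using the Cauchy-Schwarz inequality, we find $X$ in this interval such that
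$$
\int_0^T\Bigl(\sqrt{P(t,X)}+\sqrt{P(t,-X)}\Bigr)dt=o(\sqrt T).
$$
Since $\sqrt{P(0)}\in L^2$, we have $\int_{-X}^X\sqrt{P(0)}=o(\sqrt T)$. So Lemma \ref{ode}(ii) gives $|\psi(0,\pm X)|\le\exp(-X/2+o(\sqrt T))$, and Lemma \ref{tails} gives
$$
|\psi(T,\pm X)|\le\exp\bigl(-X/2\pm cT/2+o(\sqrt T)\bigr).
$$
If $|f(T,x)|\ge\delta$ and $T$ is large, then $|x|\le L$ by Lemmas \ref{static}(ii) and \ref{speed}. Applying Lemma \ref{ode}(i) between $\pm X$ and $x$, we obtain for both signs
$$
\delta\le\exp\Bigl(\mp\frac{x-cT}2+C\int_{-2L}^{2L}\sqrt{P(T,\xi)}\,d\xi+o(\sqrt T)\Bigr).
$$
Finally, the integral is $O(\sqrt T)$ by \eqref{P}.
\end{proof}

The map $(t,x)\mapsto(-t,-x)$ preserves conservative pairs and their eigenvalues. So, for a conservative pair on $\R$, the points where $|f(-T,x)|\ge\delta$ satisfy $|x+cT|=O(\sqrt T)$.

\section{Peakon resolution and the Liouville result}\label{s5}
Let $(u,\mu)$ be an admissible pair on $\R_+$. By Proposition \ref{drift}, $(c_j(t)^2)_j$ converges in $\ell^1$ as $t\to+\infty$. Since $c_j(t)$ has the sign of $j$ or vanishes, there are numbers $c_j^*$ such that
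\begin{equation}\label{limspec}
\sup_j|c_j(t)-c_j^*|\to0,\qquad\mu(t)(\R)\to2\sum_j(c_j^*)^2 .
\end{equation}
Let $J=\{j:c_j^*\ne0\}$ and $\Lambda=\{c_j^*:j\in J\}$. For $c\in\Lambda$, the set $J_c=\{j:c_j^*=c\}$ is finite. There are $\gamma_c\in\,]0,|c|/2[$ and $t_c\ge0$ such that, for $t\ge t_c$, the eigenvalues in $]c-\gamma_c,c+\gamma_c[$ are exactly the $c_j(t)$ with $j\in J_c$. We call $(t,x)$ a \emph{$c$-point} if $t\ge t_c$ and
$$
\sum_{j\in J_c}f_j(t,x)^2\ge\frac{c^2}{2\E} .
$$

Let $(\tilde u,\tilde\mu)$ be an asymptotic object along $(t_n,x_n)$. Its eigenvalues do not depend on time. We shall use two facts.
\begin{enumerate}
\item[(a)] If the $(t_n,x_n)$ are $c$-points, then $c$ is an eigenvalue of $(\tilde u,\tilde\mu)$. This follows from Lemma \ref{weak}(i).
\item[(b)] If $c$ is an eigenvalue of $(\tilde u,\tilde\mu)$ and $\xi$ is a point where the modulus of its eigenfunction at time $s$ is maximal, then $c\in\Lambda$ and $(t_n+s,x_n+\xi)$ is a $c$-point for $n$ large. This follows from Lemmas \ref{static}(iii) and \ref{weak}(ii) and from \eqref{limspec}.
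\end{enumerate}

\subsection{Separation of the speeds}
\begin{lemma}\label{rays}
Let $c\in\Lambda$. The $c$-points $(t,x)$ satisfy $x=ct+o(t)$, uniformly as $t\to+\infty$.
\end{lemma}
\begin{proof}
Let $\eps>0$. We claim that there are $S\ge1$ and $t_0\ge t_c+S$ with the following property: for every $c$-point $(t,x)$ with $t\ge t_0$, there is a $c$-point $(t-s,x')$ with $1\le s\le S$ and $|x-x'-cs|\le\eps s$.

Otherwise there are $c$-points $(t_n,x_n)$, with $t_n\ge t_c+n$, for which no $s\in[1,n]$ is suitable. By (a), an asymptotic object along $(t_n,x_n)$ has the eigenvalue $c$. By Proposition \ref{local} for negative times, we can fix $s\ge1$ such that the modulus of its eigenfunction at time $-s$ is maximal at a point $\xi$ with $|\xi+cs|\le\eps s$. By (b), $(t_n-s,x_n+\xi)$ is a $c$-point for $n$ large, a contradiction.

Starting from a $c$-point $(t,x)$ with $t\ge t_0$, we apply the claim repeatedly until we reach a $c$-point with time in $[t_0-S,t_0[$. Such points form a bounded set, by Lemmas \ref{static}(ii) and \ref{speed}. Hence $|x-ct|\le\eps t+C_\eps$.
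\end{proof}

\begin{lemma}\label{object}
Any asymptotic object along a sequence of $c$-points is of the form $\tilde u(s)=\varphi_c(\cdot-x_0-cs)$, $\tilde\nu(s)=0$.
\end{lemma}
\begin{proof}
By (a), $c$ is an eigenvalue. If $c'$ is an eigenvalue, then by (b) there are $c'$-points $(t_n,x_n+\xi)$, and Lemma \ref{rays} gives $c'=c$. By Lemma \ref{static}(iv), $\tilde\nu(s)=0$ and $\tilde u(s)$ is a translate of $\varphi_c$ for every $s$. For such a function $\tilde u^2/2+\tilde P=c\tilde u$, so the equation reduces to $\tilde u_s+c\tilde u_x=0$.
\end{proof}

\subsection{Construction of the centers}
Fix $c\in\Lambda$ and let $m$ be the cardinality of $J_c$. For $t$ large we define $\xi_1(t),\dots,\xi_m(t)$ by induction. Given $\xi_1,\dots,\xi_{l-1}$, choose a unit vector $(f,h)$ in the span of the $m$ eigenvectors of $\T(t)$ with indices in $J_c$, such that $f$ vanishes at $\xi_1,\dots,\xi_{l-1}$. Let $\xi_l(t)$ be a point where $|f|$ is maximal. By Lemma \ref{static}(iii),
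$$
\sum_{j\in J_c}f_j(t,\xi_l)^2\ge f(\xi_l)^2\ge\frac{c^2-o(1)}{\E},
$$
so $(t,\xi_l(t))$ is a $c$-point for $t$ large.

Let $t_n\to+\infty$. By Lemma \ref{object}, along a subsequence the asymptotic object at $(t_n,\xi_l(t_n))$ is $\varphi_c(\cdot-x_0-cs)$. By Lemmas \ref{weak}(i) and \ref{static}(iv), the corresponding functions $f(\cdot+\xi_l(t_n))$ converge locally uniformly, along a further subsequence, to a non zero multiple of $k_{x_0}$. Their modulus is maximal at $0$, so $x_0=0$. Since $k_0$ has no zero, $|\xi_l(t_n)-\xi_i(t_n)|\to\infty$ for $i<l$.

We relabel $\xi_1(t),\dots,\xi_m(t)$ as $x_j(t)$, $j\in J_c$, in such a way that $x_j(t)$ decreases with $j$. The sequence $t_n$ was arbitrary, and Lemma \ref{rays} separates centers with different speeds. We have thus proved that $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$ in $J$, and that
\begin{equation}\label{locconv}
u(t+s,x_j(t)+x)\to\varphi_{c_j^*}(x-c_j^*s)\quad\text{locally uniformly in }(s,x)\text{ as }t\to+\infty .
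\end{equation}
In particular $u(t,\cdot+x_j(t))\rightharpoonup\varphi_{c_j^*}$ in $H^1$.

\subsection{Strong convergence}
Let $J'\subset J$ be finite and $Q(t)=\sum_{j\in J'}\varphi_{c_j^*}(\cdot-x_j(t))$. Both $\|Q\|_{H^1}^2$ and $(u,Q)_{H^1}=2\sum_{J'}c_j^*u(t,x_j(t))$ tend to $2\sum_{J'}(c_j^*)^2$. By \eqref{limspec},
$$
\|u(t)-Q(t)\|_{H^1}^2+\nu(t)(\R)=\mu(t)(\R)-2(u,Q)_{H^1}+\|Q\|_{H^1}^2\longrightarrow2\sum_{j\in J\setminus J'}(c_j^*)^2 .
$$
Since $J'$ is arbitrary, $\nu(t)(\R)\to0$, and \eqref{res2} follows.

\subsection{Convergence of $\dot x_j$}
We claim that
\begin{equation}\label{incr}
\sup_{0\le s\le2}|x_j(t+s)-x_j(t)-c_j^*s|\to0 .
\end{equation}
Let $t_n\to+\infty$, $s_n\in[0,2]$ and $j\in J_c$, and set $p_n=x_j(t_n)+cs_n$. By \eqref{locconv}, $u(t_n+s_n,p_n+\cdot)\to\varphi_c$ locally uniformly. By \eqref{res2} with $J'$ large, there is $i\in J'$ such that $p_n-x_i(t_n+s_n)$ has a finite limit along a subsequence. Comparing with \eqref{locconv} for the index $i$, we see that $c_i^*=c$ and that this limit is $0$. Doing so for all $j\in J_c$, we get a strictly increasing map $j\mapsto i$ from $J_c$ to itself. It is the identity, which proves \eqref{incr}.

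Take $\chi\in C_c^\infty(]-1,1[)$ with $\sum_{n\in\Z}\chi(\cdot-n)=1$, and define $x_j$ arbitrarily at the times where it is not yet defined. By \eqref{incr}, the smooth function
$$
c_j^*t+\sum_n\chi(t-n)\bigl(x_j(n)-c_j^*n\bigr)
$$
differs from $x_j(t)$ by $o(1)$, and its derivative tends to $c_j^*$. We take it as the new $x_j$. This proves \eqref{res1} and does not affect \eqref{res2}.

\subsection{End of the proof of Theorem \ref{resolution}}
Let $u$ be the conservative solution emanating from $u_0$. Since $\nu(0)=0$, Proposition \ref{drift} gives $c_j^*=c_j(u_0)$. Eigenvalues being simple, each $J_c$ has one element, and $x_j(t)$ is within $o(1)$ of a point where $|f_j(t)|$ is maximal.

Let $\eps>0$. By \eqref{res2} and $\nu(t)(\R)\to0$, there are a finite set $J'$ and $R>0$ such that, for $T$ large, the integral of $P(T)$ outside the intervals $[x_i(T)-R,x_i(T)+R]$, $i\in J'$, is at most $\eps^2$. Hence $\int_{-2L}^{2L}\sqrt{P(T)}\le C_\eps+2\eps\sqrt L$. So this integral is $o(\sqrt T)$, and Proposition \ref{local} gives \eqref{res3}. \qed

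\subsection{Proof of Theorem \ref{liouville}}
The function $u(-t,-x)$ is an admissible solution. Its eigenvalues at time $t$ are the $c_j(-t)$ for almost every $t$. So Theorem \ref{resolution} applies to it, with the speeds $c_j^-=\lim_{t\to-\infty}c_j(t)$. If two of them were non zero, \eqref{res1} would give two sequences of points, at a distance tending to infinity from each other, where $|u(t_n)|$ is bounded below by a positive constant. This contradicts \eqref{loc}.

Since $D\ge0$, Proposition \ref{drift} gives $|c_j(t)|\le|c_j^-|$. So there is at most one eigenvalue at each time. By Lemma \ref{static}(i) and (iv), $u(t)=p(t)\varphi(\cdot-q(t))$ for all $t$, possibly with $p(t)=0$. The flux $u^2/2+P$ is bounded in $L^1$, so $\int u=2p$ is constant. As in Lemma \ref{object}, $u_t+pu_x=0$, which is the desired result. For a conservative solution and $t_n\to+\infty$, we apply this to $u(-t,-x)$. \qed

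\section{Asymptotic stability of the peakon and of trains of peakons}\label{s6}
\begin{lemma}\label{HW}
For all $u_0,u_1\in H^1(\R)$ we have $\sum_j|c_j(u_0)-c_j(u_1)|^2\le\frac12\|u_0-u_1\|_{H^1}^2$.
\end{lemma}
\begin{proof}
The $c_j(u_i)$ are the eigenvalues of $A_i/2$, and $\|A_0-A_1\|_{HS}^2=2\|u_0-u_1\|_{H^1}^2$ by Lemma \ref{static}. The Hoffman-Wielandt inequality \cite{HW} states that the Euclidean distance between the ordered spectra of two symmetric matrices is at most their Hilbert-Schmidt distance. If $u_0,u_1$ are finite sums of peakons and antipeakons, we apply it on a finite dimensional space containing both ranges, of dimension at least twice the sum of the ranks. The ordered spectra are then matched according to the index $j$, which gives the result. The general case follows by density and Fatou's lemma.
\end{proof}

Let $v=\sum_{i=1}^Np_i\varphi(\cdot-q_i)$, with $p_i\in\R\setminus\{0\}$ and distinct $q_i$. By \eqref{Amulti}, the non zero $c_j(v)$ are the $N$ distinct eigenvalues $\lambda_1,\dots,\lambda_N$ of the invertible matrix $(p_le^{-|q_i-q_l|/2})_{i,l}$.

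\begin{theorem}\label{trains}
Let $v$ be as above and $0<\theta<\min_i|\lambda_i|$. Let $u$ be the conservative solution emanating from $u_0\in H^1(\R)$, with $\delta:=\|u_0-v\|_{H^1}<\sqrt2\,\theta$. There exist distinct non zero numbers $\lambda_i^*$ with $\sum_i|\lambda_i^*-\lambda_i|^2\le\delta^2/2$, and smooth functions $x_i$ with $\dot x_i\to\lambda_i^*$, such that $u(t,\cdot+x_i(t))\rightharpoonup\varphi_{\lambda_i^*}$ in $H^1(\R)$ as $t\to+\infty$. Moreover $\zeta(t)=u(t)-\sum_{i=1}^N\varphi_{\lambda_i^*}(\cdot-x_i(t))$ satisfies
$$
\lim_{t\to+\infty}\|\zeta(t)\|_{H^1(|x|>\theta t)}=0,\qquad\lim_{t\to+\infty}\|\zeta(t)\|_{H^1(\R)}\le\delta .
$$
\end{theorem}
\begin{proof}
Let $J_0=\{j:c_j(v)\ne0\}$. By Lemma \ref{HW},
$$
\sum_{j\in J_0}|c_j(u_0)-c_j(v)|^2+\sum_{j\notin J_0}c_j(u_0)^2\le\frac{\delta^2}2<\theta^2 .
$$
Thus $c_j(u_0)\ne0$ for $j\in J_0$, and we take these numbers as the $\lambda_i^*$. Theorem \ref{resolution} with $J'=J_0$ gives all the claims except the limit in $H^1(|x|>\theta t)$. For $j\in J\setminus J_0$ we have $|c_j(u_0)|<\theta$, so $\varphi_{c_j^*}(\cdot-x_j(t))$ tends to $0$ in that norm. We conclude by \eqref{res2}, with $J'\supset J_0$ arbitrarily large.
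\end{proof}

\begin{proof}[Proof of Theorem \ref{asympstab}]
The first part is the case $N=1$ of Theorem \ref{trains}. For the optimality, let $\theta<\theta'<c$ and $u_0=\varphi_c+\varphi_{\theta'}(\cdot+R)$, so that $\delta=\sqrt2\,\theta'$. As $R\to\infty$, the two eigenvalues of $u_0$ tend to $c$ and $\theta'$. For $R$ large, two peakons with different speeds thus remain in the region $x>\theta t$, and the conclusion fails.
\end{proof}

\begin{remark}\label{dissip}
The peakon is unstable in $H^1$ for the dissipative flow. Indeed, let $u_0=\varphi_c-\frac cn\sum_{i=1}^n\varphi(\cdot-i)$, so that $\|u_0-\varphi_c\|_{H^1}=O(cn^{-1/2})$. The dissipative solution is a multipeakon. Its weights keep their signs between collisions, and at a collision a peakon and an antipeakon merge, the total weight being preserved \cite{HR2,Kr}. Here the total weight is zero. As long as $u\ne0$, the leftmost weight is therefore positive and the others are negative, so that $\int xu<0$. Between collisions $E(u)$ is constant and $\frac d{dt}\int xu=\int(u^2/2+P)\ge E(u)/2$. So collisions go on until $u$ vanishes, which happens in finite time.
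\end{remark}

\section{Appendix}
\subsection{Proof of Lemma \ref{reg}}
(i) By Jensen's inequality, $w_\eps\ge(\partial_xu_\eps)^2$ and $u_\eps^2+w_\eps\le\mu_\eps$. The regularity in time is clear, and the matrix is $U_\eps$ because $U$ is affine in $(u,w)$. By \eqref{holder}, $u_\eps(t)$ differs from the purely spatial regularization of $u(t)$ by $O(\eps)$ in $H^1$. So $u_\eps(t)\to u(t)$ in $H^1$, and $A^\eps\to A$ in norm. By right continuity, $w_\eps(t)\to w(t)$ tightly. Hence the non negative measures $w_\eps-(\partial_xu_\eps)^2$ converge tightly to $\nu$. This convergence is uniform on the bounded equicontinuous family $\{fh:\|f\|,\|h\|\le1\}$. Thus $(B^\eps)^2\to B^2$ in norm, and so do the square roots.

(ii) Regularizing \eqref{zc}, we obtain \eqref{zce} with
$$
K^\eps=\bigl([U_\eps,V_\eps]-[U,V]_\eps\bigr)-[U_\eps,R^\eps],\qquad R^\eps=(uU)_\eps-uU_\eps .
$$
By \eqref{comm}, the first bracket equals $-2z\bigl((u_x)_\eps r_\eps-(u_xr)_\eps\bigr)e_{21}$. Its coefficients tend to $0$ in $L^1(]t_1,t_2[\times\R)$, since $u_x$, $u$ and $P-u^2$ belong to $L^\infty_tL^2_x$.

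The term $[U_\eps,R^\eps]$ is a polynomial in $z$ of degree at most $3$, so it suffices to estimate it for each fixed $z$. Let $\omega_\eps(t)$ be the supremum over $x$ of the oscillation of $u$ on $[t,t+\eps^2]\times[x-\eps,x+\eps]$. The lower left entry of $R^\eps$ is bounded by $C\omega_\eps(1+w_\eps)$, and the others by $C\omega_\eps(1+|u_x|_\eps)$. In a product of two $2\times2$ matrices the two lower left entries are never multiplied together. Hence
$$
|[U_\eps,R^\eps]|\le C\omega_\eps\,(1+|u_x|_\eps)(1+|u_x|_\eps+w_\eps).
$$
The last factor is bounded in $\|\cdot\|_{ul}$, and $|u_x|_\eps\le C\eps^{-1/2}$ pointwise. Set
$$
d_\eps(t)=\sup_x\|u_x(t)\|_{L^2(x-\eps,x+\eps)} .
$$
By \eqref{holder}, $\omega_\eps(t)\le C\sqrt\eps\,(d_\eps(t')+\sqrt\eps)$ for every $t'\in[t,t+\eps^2]$. Averaging in $t'$, we get
$$
\int_{t_1}^{t_2}\|[U_\eps,R^\eps]\|_{ul}\,dt\le C\int_{t_1}^{t_2+1}\bigl(d_\eps(t)+\sqrt\eps\bigr)\,dt .
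$$
Now $d_\eps\le\sqrt\E$, and $d_\eps(t)\to0$ for each $t$ because $u_x(t)\in L^2$. We conclude by dominated convergence. \qed

\subsection{Optimality of the exponent in \eqref{res3}}
\begin{proposition}\label{sharp}
Let $u_0\in H^1(\R)\setminus\{0\}$ be such that $y_0=u_0-u_0''$ is a non negative, possibly infinite, measure supported in $\R_+$. Let $c=c_1(u_0)$. For the conservative solution emanating from $u_0$ and $T$ large,
$$
x_1(T)-cT\ge\frac1c\int_0^{cT/2}u_0\,dx-C .
$$
In particular, if $y_0=(1+x)^{-\alpha}\mathbf 1_{x\ge0}$ with $1/2<\alpha<1$, then $x_1(T)-cT\gtrsim T^{1-\alpha}$.
\end{proposition}
\begin{proof}
We have $\T(0)\ge0$, hence $\T(T)\ge0$ by Proposition \ref{drift}. This forces $B=0$ and $A\ge0$ at time $T$, so $y=y(T)$ is a non negative measure. Let $f=f_1(T)$. It maximizes $\langle Af,f\rangle/\|f\|^2$, and so does $|f|$. By simplicity we may assume $f\ge0$. From $f=zAf=z\int k_\xi f(\xi)\,dy(\xi)$ we get $|f'|\le f/2$.

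The left continuous function $\beta=f/2+f'$ thus satisfies $0\le\beta\le f$ and
$$
\beta'=\beta/2-zfy\le(1/2-zy)\beta .
$$
Let $x$ be a maximum point of $f$. Then $\beta(x)\ge f(x)/2\ge c/(2\sqrt\E)$. Integrating the inequality above, we find for $X$ large
$$
\frac c{2\sqrt\E}\le f(-X)\exp\Bigl(\frac{x+X}2-z\,y([-X,x[)\Bigr).
$$
Since $y_0$ vanishes on $]-\infty,0[$, we have $|\psi(0,-X)|\le Ce^{-X/2}$. We bound $f(-X)$ by Lemma \ref{tails} and let $X\to\infty$, using Lemma \ref{speed}. This gives
$$
x-cT\ge c^{-1}y(]-\infty,x[)-C .
$$

Let $\chi\in C_c^\infty(]-1,3c/4[)$, with $0\le\chi\le1$ and $\chi=1$ on $[0,c/2]$, and let $\chi_T=\chi(\cdot/T)$. By Proposition \ref{local}, $x>3cT/4$ for $T$ large. Hence
\begin{align*}
y(]-\infty,x[)&\ge\int u(T)(\chi_T-\chi_T'')\\
&=\int u_0\chi_T+\int_0^T\!\!\int(u^2/2+P)\chi_T'-\int u(T)\chi_T''\ \ge\ \int_0^{cT/2}u_0-C ,
\end{align*}
because $u_0\ge0$ and $|\chi_T'|\le C/T$. Since $x_1(T)=x+o(1)$, the estimate follows. In the example, $u_0\in H^2(\R)$ and $u_0(x)\gtrsim(1+x)^{-\alpha}$ for $x\ge0$.
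\end{proof}

\begin{thebibliography}{99}
\bibitem{BSS} R. Beals, D. H. Sattinger and J. Szmigielski, Multipeakons and the classical moment problem, Adv. Math. 154 (2000), 229--257.
\bibitem{BCZ} A. Bressan, G. Chen and Q. Zhang, Uniqueness of conservative solutions to the Camassa-Holm equation via characteristics, Discrete Contin. Dyn. Syst. 35 (2015), 25--42.
\bibitem{BC1} A. Bressan and A. Constantin, Global conservative solutions of the Camassa-Holm equation, Arch. Ration. Mech. Anal. 183 (2007), 215--239.
\bibitem{BC2} A. Bressan and A. Constantin, Global dissipative solutions of the Camassa-Holm equation, Anal. Appl. 5 (2007), 1--27.
\bibitem{CH} R. Camassa and D. Holm, An integrable shallow water equation with peaked solitons, Phys. Rev. Lett. 71 (1993), 1661--1664.
\bibitem{CM} A. Constantin and L. Molinet, Global weak solutions for a shallow water equation, Comm. Math. Phys. 211 (2000), 45--61.
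\bibitem{CS} A. Constantin and W. Strauss, Stability of peakons, Comm. Pure Appl. Math. 53 (2000), 603--610.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.
\bibitem{Eck} J. Eckhardt, The inverse spectral transform for the conservative Camassa-Holm flow with decaying initial data, Arch. Ration. Mech. Anal. 224 (2017), 21--52.
\bibitem{EK1} J. Eckhardt and A. Kostenko, Quadratic operator pencils associated with the conservative Camassa-Holm flow, Bull. Soc. Math. France 145 (2017), 47--95.
\bibitem{EK2} J. Eckhardt and A. Kostenko, The conservative Camassa-Holm flow with step-like irregular initial data, arXiv:2310.06658.
\bibitem{ET1} J. Eckhardt and G. Teschl, On the isospectral problem of the dispersionless Camassa-Holm equation, Adv. Math. 235 (2013), 469--495.
\bibitem{ET2} J. Eckhardt and G. Teschl, A coupling problem for entire functions and its application to the long-time asymptotics of integrable wave equations, Nonlinearity 29 (2016), 1036--1046.
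\bibitem{EM} K. El Dika and L. Molinet, Stability of multipeakons, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1517--1532.
\bibitem{GLW} Y. Gao, H. Liu and T. K. Wong, Stability of peakons of the Camassa-Holm equation beyond wave breaking, J. Math. Phys. 63 (2022), 121503.
\bibitem{GHR} K. Grunert, H. Holden and X. Raynaud, A continuous interpolation between conservative and dissipative solutions for the two-component Camassa-Holm system, Forum Math. Sigma 3 (2015), e1.
\bibitem{HW} A. J. Hoffman and H. W. Wielandt, The variation of the spectrum of a normal matrix, Duke Math. J. 20 (1953), 37--39.
\bibitem{HR1} H. Holden and X. Raynaud, Global conservative solutions of the Camassa-Holm equation -- a Lagrangian point of view, Comm. Partial Differential Equations 32 (2007), 1511--1549.
\bibitem{HR2} H. Holden and X. Raynaud, Global dissipative multipeakon solutions of the Camassa-Holm equation, Comm. Partial Differential Equations 33 (2008), 2040--2063.
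\bibitem{Kr} W. Kry\'nski, Dissipative prolongations of the multipeakon solutions to the Camassa-Holm equation, arXiv:1709.00258.
\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001), 219--254.
\bibitem{McK} H. P. McKean, Fredholm determinants and the Camassa-Holm hierarchy, Comm. Pure Appl. Math. 56 (2003), 638--680.
\bibitem{Mo1} L. Molinet, A Liouville property with application to asymptotic stability for the Camassa-Holm equation, Arch. Ration. Mech. Anal. 230 (2018), 185--230; arXiv:1804.06225.
\bibitem{Mo2} L. Molinet, Asymptotic stability for some non positive perturbations of the Camassa-Holm peakon with application to the antipeakon-peakon profile, arXiv:1804.06230.
\bibitem{XZ} Z. Xin and P. Zhang, On the weak solutions to a shallow water equation, Comm. Pure Appl. Math. 53 (2000), 1411--1433.
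\end{thebibliography}
\end{document}
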